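# The extension problem for fully nonlinear flows of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** An embedded surface in three dimensions, moving by a uniformly parabolic curvature flow, is shown to remain regular as long as its speed has an increasing majorant which is square integrable in time. The flow may be anisotropic and fully nonlinear. A monotonicity formula built from the Gauss curvature takes the place of Huisken's.

## 1. Introduction

In two space variables the regularity theory for parabolic equations needs no concavity. The basic estimate is due to Andrews [A, Theorem 5 and Section 3]:

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$, and let $u\in C^3(\Omega\times(0,T])$ satisfy $u_t=G(D^2u,Du,u,x,t)$. Suppose that $G$ is Lipschitz, with $\lambda I\le[\dot G^{ij}]\le\Lambda I$ for some $\Lambda\ge\lambda>0$, on a convex set containing the values of its arguments. If $\Omega'\subset\subset\Omega$ and $\tau>0$, then $D^2u$ and $u_t$ are Hölder continuous on $\Omega'\times[\tau,T]$. The exponent and the constant depend only on $\lambda$, $\Lambda$, $\operatorname{Lip}G$, $\tau$, $d(\Omega',\partial\Omega)$ and $\sup(|D^2u|+|Du|+|u_t|)$.*

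Consequently a surface moving by a uniformly parabolic flow stays regular while its whole second fundamental form is bounded. The equation, however, involves only one function of the second fundamental form, namely the speed. The *extension problem* asks whether a bound on the speed is already enough. For the mean curvature flow of surfaces it was solved by Li and Wang [LW1]:

**Theorem 2.** *If a closed embedded surface in $\mathbb R^3$ moves by mean curvature and first becomes singular at time $T<\infty$, then its mean curvature is unbounded on $[0,T)$.*

Guo [G] treated free boundaries. Li and Wang [LW2] later showed that tangent flows have multiplicity one when the mean curvature is $O((T-t)^{-1/2})$, and Bamler and Kleiner [BK] removed that hypothesis. The analogue of Theorem 2 fails for hypersurfaces in $\mathbb R^N$, $N\ge8$ [St], and for Lagrangian flows [SS].

The theory for surfaces rests on Huisken's monotonicity formula [H], which supplies area bounds and self-similar limits. No such formula is known for anisotropic flows. Even for stationary surfaces, the usual monotonicity essentially characterises the area functional [Al]. A fully nonlinear flow need have no variational structure at all. I know of no earlier extension theorem for general embedded surfaces in either setting.

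In this paper I prove such a theorem for flows of the generality of Theorem 1. A *flow* in $U\times I$, with $U\subset\mathbb R^3$ open, means a smooth properly embedded hypersurface $\mathcal M\subset U\times I$ transverse to the time slices. Its slices are written $M_t$. Let $\nu$ be a local unit normal of $M_t$, and regard $A=-D\nu$ as a symmetric $3\times3$ matrix with $A\nu=0$. The equation for the velocity $V$ in the direction $\nu$ is
$$V=F(A,\nu,x,t).\tag{1}$$
It is assumed to be uniformly parabolic, Lipschitz, and independent of the choice of normal. That is, for all $B\ge0$ with $B\nu=0$ and all rotations $O$,
$$\lambda\operatorname{tr}B\le F(A+B,\nu,x,t)-F(A,\nu,x,t)\le\Lambda\operatorname{tr}B,\tag{2}$$
$$|F(OAO^T,O\nu,x',t')-F(A,\nu,x,t)|\le\Lambda(1+|A|)\bigl(|O-I|+|x'-x|+|t'-t|\bigr),\tag{3}$$
$$F(-A,-\nu,x,t)=-F(A,\nu,x,t).\tag{4}$$

These conditions hold in each of the following cases:

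- the anisotropic mean curvature flow $V=m(\nu)\operatorname{tr}(D^2\gamma(\nu)A)$, for any smooth uniformly convex norm $\gamma$ and any smooth even mobility $m>0$;
- the mean curvature flow of any Riemannian three-manifold, written in local coordinates;
- the flows $V=f(k_1)+f(k_2)$, where $k_1,k_2$ are the principal curvatures and $f$ is odd with $\lambda\le f'\le\Lambda$.

By (4), a speed which is concave in $A$ is also convex. So every example which is not quasilinear lies outside the Evans–Krylov theory.

**Theorem 3.** *Let $\mathcal M$ be a solution of (1) in $U\times[0,T)$, where $T<\infty$ and $F$ satisfies (2)–(4). Suppose that $|V|\le\mu(t)$ on $M_t$, where $\mu$ is nondecreasing and*
$$\int_0^T\mu(t)^2\,dt<\infty.$$
*Then $|A|$ is bounded on $U'\times[0,T)$ for every $U'\subset\subset U$. As $t\to T$, the surfaces $M_t$ converge locally in $C^2$, with multiplicity one, to a properly embedded $C^{2,\alpha}$ surface in $U$, possibly empty.*

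The theorem is local, and nothing is assumed about area, genus, convexity or behaviour near $\partial U$. For closed surfaces it gives the following.

**Theorem 4.** *Let $F$ be smooth and satisfy (2)–(4) for all $x\in\mathbb R^3$ and $t\ge0$. Let $M_t$ be a closed embedded solution of (1) on a maximal time interval $[0,T)$. If $T<\infty$, then*
$$\int_0^T\ \sup_{s\le t}\ \max_{M_s}V^2\,dt=\infty.$$
*In particular the speed is unbounded. The same holds in a complete Riemannian three-manifold, for smooth equations satisfying (2)–(4) in local coordinates.*

The shrinking sphere shows that the exponent $2$ cannot be lowered. I have not been able to reach the borderline case in which $\sqrt{T-t}\,\sup|V|$ is only assumed small. Thus for closed surfaces moving by mean curvature in $\mathbb R^3$, the results of [LW2] and [BK] remain stronger than Theorem 4.

The overall plan is that of Li and Wang: first show that tangent flows are planes, and then study the distance between two sheets. Both steps need different tools here.

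- The main new tool is Theorem 7, which bounds area and total curvature simultaneously. It rests on the fact that the Gauss map of a slowly moving solution is quasiconformal in the sense of Simon [S1]. It reverses the order of Ilmanen's local Gauss–Bonnet estimate [I], in which an area bound is an input.
- Multiple sheets are excluded by a barrier made from the classical radial subsolution $|x|^\gamma$, $\gamma<1$, of planar elliptic equations. This replaces the stability argument of [LW1].
- A sliding argument, together with Theorem 1, replaces Brakke's regularity theorem.

The treatment of small total curvature and of concentration points follows Choi and Schoen [CS] and White [W].

## 2. Background results

Throughout, $H$ and $K$ are the mean and Gauss curvatures, and integrals over surfaces are taken with respect to area. In this section constants depend only on $\lambda$ and $\Lambda$.

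### 2.1 Scaling

To keep track of rescalings, replace (3) by
$$|F(OAO^T,O\nu,x',t')-F(A,\nu,x,t)|\le\Lambda(\sigma+|A|)\bigl(|O-I|+\sigma|x'-x|+\sigma|t'-t|\bigr),\tag{5}$$
where $0\le\sigma\le1$. From now on a *solution* means a solution of (1) with $F$ satisfying (2), (4) and (5).

The *rescaling* of $\mathcal M$ about $(x_0,t_0)$ at scale $R\le1$ has slices $R^{-1}(M_{t_0+R^2t}-x_0)$. It is a solution with speed $RF(A/R,\nu,x_0+Rx,t_0+R^2t)$, and with $\sigma$ replaced by $R\sigma$. Rotations of space also preserve the class of solutions.

Conditions (4) and (5) give $|F(0,\nu,x,t)|\le C\sigma$. By (2),
$$V-F(0,\nu,x,t)=a_1k_1+a_2k_2$$
with $a_1,a_2\in[\lambda,\Lambda]$. Squaring this identity and dividing by $2a_1a_2$ leads to the second of the inequalities
$$|V|\le C(|A|+\sigma),\qquad K\le-\beta|A|^2+C(V^2+\sigma^2),\qquad\beta=\frac{\lambda}{2\Lambda}.\tag{6}$$

### 2.2 Graphs

A sheet of a solution which is the graph of a function $u$ with $|Du|\le1$ satisfies $u_t=G(D^2u,Du,u,x,t)$, where $G=\sqrt{1+|Du|^2}\,F$. By (4), all sheets over a given plane satisfy the *same* equation.

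By (2), $G$ is uniformly monotone in $D^2u$, with constants $0<\lambda'\le\Lambda'$. By (2) and (5), its Lipschitz constant in the other variables is at most $C(\sigma+|D^2u|)$. Hence the difference $w$ of two sheets $u_1$ and $u_2$ satisfies
$$\mathcal Pw:=w_t-a^{ij}D_iD_jw-b^iD_iw-cw=0,\tag{7}$$
where
$$\lambda'I\le[a^{ij}]\le\Lambda'I,\qquad |b|+|c|\le C(\sigma+|D^2u_1|+|D^2u_2|).$$
This needs only two spatial derivatives and one time derivative. In particular Hopf's strong maximum principle applies: two stationary $C^2$ sheets which touch, one lying locally on one side of the other, coincide near the point of contact.

**Lemma 5.** *There is $c>0$ with the following property. Let $\mathcal M$ be a solution in $B_1\times[-1,0]$ with $|A|\le2$ and $0\in M_0$. Then the sheet through $(0,0)$ contains a graph over $\{x\in T_0M_0:|x|\le c\}\times[-c^2,0]$ with $|Du|\le1$. On this graph $D^2u$ and $u_t$ have Hölder norms at most $C$.*

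*Proof.* At time $0$ the curvature bound gives a graph over the disc of radius $2c$, with $|u|\le Cc^2$. Continue it backwards in time, but not beyond $-4c^2$, for as long as $|Du|<1$. During this time $|D^2u|+|u_t|\le C$ by (6). Therefore $|u|\le Cc^2$, and $|Du|\le Cc$ by interpolation. If $c$ is small, the graph thus persists until time $-4c^2$. Now apply Theorem 1. ∎

### 2.3 Small total curvature

**Lemma 6.** *There are $\varepsilon_0>0$ and a function $\phi$, with $\phi(\varepsilon)\to0$ as $\varepsilon\to0$, such that the following hold.*

(i) *Let $\mathcal M$ be a solution in $B_2\times[-1,0)$ with*
$$\int_{M_t\cap B_{\sqrt{-t}}(x)}|A|^2\le\varepsilon_0\qquad\text{for all }x\in B_1,\ t\in[-1,0).$$
*Then $|A|\le4$ on $B_{1/2}\times[-\frac14,0)$.*

(ii) *Let $\mathcal M$ be a solution in $B_{2\rho}(x)\times[t_0-\rho^2,t_0]$, where $\rho\le1$. Suppose that $\int_{M_t\cap B_{2\rho}(x)}|A|^2\le\varepsilon\le\varepsilon_0$ at each time. Then $|A|\le\phi(\varepsilon)/\rho$ on $B_{\rho/4}(x)\times[t_0-\rho^2/16,t_0]$.*

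*Proof.* (i) Put $d=\min\{1-|x|,\,1-\sqrt{-t}\}$ and fix $t^*<0$. Let $(x_1,t_1)$ maximise $d|A|$ on the part of $\mathcal M$ in $\bar B_1\times[-1,t^*]$. Write $Q=|A|(x_1,t_1)$, and suppose that $Q\,d(x_1,t_1)>2$.

On $B_{1/Q}(x_1)\times[t_1-Q^{-2},t_1]$ we have $d\ge\frac12d(x_1,t_1)$, and so $|A|\le2Q$. Rescale about $(x_1,t_1)$ at scale $1/Q$ and apply Lemma 5. For a small fixed $c_1$, the rescaled graph has $|A|\ge\frac12$ and $|u|\le c_1/2$ over the disc of radius $c_1/2$ at time $-c_1^2$.

Hence at the time $t=t_1-c_1^2Q^{-2}$, the integral of $|A|^2$ over $B_{c_1/Q}(x_1)$ is at least $\pi c_1^2/16$. Since $c_1/Q\le\sqrt{-t}$, this is impossible if $\varepsilon_0<\pi c_1^2/16$. Thus $d|A|\le2$, which proves (i).

(ii) Rescale to $\rho=1$. By (i) and Lemma 5, each point in question lies on a graph of definite size on which $A$ has bounded Hölder norm. On such a graph a small $L^2$ norm forces a small supremum. ∎

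### 2.4 Integral formulae

Let $y$ be the position vector of a surface, $y^T$ its tangential part, $r=|y|$ and $p=y\cdot\nu$. Then
$$\operatorname{div}y^T=2+pH,\qquad\nabla p=-Ay^T.\tag{8}$$

Suppose the surface moves with velocity $W\nu$. Then $\partial_t\nu=-\nabla W$, and the area element changes at the rate $-WH$. Also $\partial_tK=A^*:\nabla^2W+WHK$, where $A^*$ is the cofactor tensor of $A$ on the tangent plane.

The Codazzi equations give $\operatorname{div}A^*=0$. For a function $\eta$ on $\mathbb R^3$ we have $\nabla^2\eta=D^2\eta+(D\eta\cdot\nu)A$ on the tangent plane. Integrating by parts twice therefore gives, for $\eta\in C_c^2(\mathbb R^3)$,
$$\frac d{dt}\int\eta K=\int W\bigl(3K\,D\eta\cdot\nu+A^*:D^2\eta\bigr).\tag{9}$$

I will also use the following consequence of Simon's monotonicity identity [S2, Section 1]. If $\Sigma$ is properly immersed in $B_2$ and $0<\rho\le1$, then
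$$\rho^{-2}|\Sigma\cap B_\rho|+\int_{\Sigma\cap B_1}\frac{p^2}{r^4}\le C\int_{\Sigma\cap B_2}(1+H^2).\tag{10}$$

## 3. A monotonicity formula

The next result uses neither an equation of motion nor embeddedness. Put $q=(1-r^4)_+$.

**Theorem 7.** *For each $\beta\in(0,1]$ there are $\varepsilon_1,\delta>0$ and $N,C\ge1$ with the following property. Let $\Sigma_\tau$ be a smooth family of surfaces, properly immersed in a neighbourhood of $\bar B_1$, with normal velocity $p+W$. Suppose that in $B_1$*
$$|W|\le\varepsilon,\qquad K\le-\beta|A|^2+\varepsilon^2,$$
*where $0<\varepsilon(\tau)\le\varepsilon_1$, and $\varepsilon^2$ is locally Lipschitz with $(\varepsilon^2)'\le\varepsilon^2$. Define*
$$\mathcal E=\int_{\Sigma_\tau}\bigl(-q^4K+N\varepsilon^2q^2\bigr),\qquad \mathcal G=\mathcal E+\delta\int_{\Sigma_\tau}q^3|y^T|^2.$$
*Then*
$$\beta\int q^4|A|^2\le\mathcal E,\qquad\int q^4\le C\mathcal G,\tag{11}$$
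*and for almost every $\tau$*
$$\mathcal E'\le C\varepsilon^2\mathcal G,\qquad \mathcal G'+C^{-1}\int q^3\bigl(r^4|A|^2+p^2\bigr)\le C\varepsilon^2\mathcal G.\tag{12}$$

The proof occupies Sections 3.1–3.3, where constants depend only on $\beta$. Up to reparametrisation, the motion is the sum of the dilation $\partial_\tau y=y$ and the normal motion $W\nu$. Their contributions will be computed separately. Write
$$\mathcal D=\int r^4q^3|A|^2,\qquad\mathcal I=\int q^4(1+|A|^2),\qquad\mathcal J=\int q.$$
Since $q+r^4=1$ in $B_1$,
$$\int q^3|A|^2\le\mathcal I+\mathcal D.\tag{13}$$

### 3.1 The curvature term

Let $\mathcal K=-\int q^4K$. The product of $K$ with the area element is invariant under dilation. So the dilation contributes
$$16\int r^4q^3K\le-16\beta\mathcal D+16\varepsilon^2\mathcal J$$
to $\mathcal K'$. By (9), the normal motion contributes at most
$$C\varepsilon\int\bigl(r^3q^3|A|^2+r^2q^2|A|\bigr).$$
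Young's inequality gives
$$C\varepsilon r^3\le\beta r^4+C'\varepsilon^4,\qquad C\varepsilon r^2q^2|A|\le\beta r^4q^3|A|^2+C'\varepsilon^2q.$$
Using (13), we find for small $\varepsilon_1$ that
$$\mathcal K'\le-2\beta\mathcal D+C\varepsilon^2(\mathcal I+\mathcal J).\tag{14}$$

### 3.2 The area terms

The weight in $\mathcal J$ is too large near $\partial B_1$ to be controlled by $\mathcal I$. This term is absorbed by the outflow of area. Let $\mathcal B=\int q^2$. Then
$$\mathcal B'=\int(10q^2-8q)-\int W\bigl(8qr^2p+q^2H\bigr).$$
Take $\varepsilon_1\le\frac18$, and use $\varepsilon q^2|H|\le q+\varepsilon^2q^3|A|^2$. This gives
$$\mathcal B'+\mathcal B\le\int(11q^2-6q)+\varepsilon^2(\mathcal I+\mathcal D).$$
Since $11q^2\le5q+Cq^4$ and $(\varepsilon^2)'\le\varepsilon^2$, it follows that
$$(\varepsilon^2\mathcal B)'\le-\varepsilon^2\mathcal J+C\varepsilon^2\mathcal I+\varepsilon^4\mathcal D.\tag{15}$$

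Next let $\mathcal A=\int q^3|y^T|^2$. The dilation contributes $\int(4q^3-12r^4q^2)|y^T|^2$ to $\mathcal A'$. By (8),
$$0=\int\operatorname{div}(r^2q^3y^T)=\int(2q^3-12r^4q^2)|y^T|^2+\int r^2q^3(2+pH).$$
So this contribution equals
$$-\int q^3\bigl(2p^2+r^2pH\bigr).$$

Under the normal motion, $\partial_\tau|y^T|^2=2p\,y^T\cdot\nabla W$. After an integration by parts using (8), its contribution is
$$\int W\Bigl(12q^2r^2p|y^T|^2-4q^3p+q^3\bigl(2A(y^T,y^T)-H|y^T|^2-2p^2H\bigr)\Bigr).$$
This is at most $C\varepsilon\int(q^2|p|+q^3r^2|A|)$. Young's inequality now gives
$$\mathcal A'\le-\int q^3p^2+C\mathcal D+C\varepsilon^2\mathcal J.\tag{16}$$

It is essential that $A$ enters (16) only with the weight $r^4$. No control of the curvature near the origin is needed.

### 3.3 Combining the estimates

We have $\mathcal E=\mathcal K+N\varepsilon^2\mathcal B$. Choose first $N$ large and then $\varepsilon_1$ small. Then (14) and (15) give
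$$\mathcal E'\le-\beta\mathcal D-\varepsilon^2\mathcal J+C\varepsilon^2\mathcal I.$$
Adding a small multiple $\delta$ of (16) gives
$$\mathcal G'\le-\frac\beta2\mathcal D-\delta\int q^3p^2+C\varepsilon^2\mathcal I.$$

The first inequality of (11) follows from the hypothesis on $K$, since $N\ge1$. For the second, integrate $\operatorname{div}(q^4y^T)$:
$$2\int q^4=16\int r^2q^3|y^T|^2-\int q^4pH\le16\mathcal A+\int q^4+\int q^4|A|^2.$$
This proves (11). It also shows that $\mathcal I\le C\mathcal G$, so (12) follows. ∎

### 3.4 Application to the flow

Assume the hypotheses of Theorem 3. Replacing $\mu$ by $\max\{\mu,1\}$, we may suppose $\mu\ge1$. Fix $x_0\in U$ and $L\ge1$. For $x_1$ near $x_0$ and $\tau$ large, put
$$\Sigma_\tau=\frac{M_t-x_1}{L\sqrt{T-t}},\qquad T-t=e^{-2\tau},\qquad f(\tau)=e^{-\tau}\mu(t).$$
These surfaces have normal velocity $p+W$ with $|W|\le2f$. By (6) they satisfy $K\le-\beta|A|^2+CL^2f^2$. Moreover $f^2\,d\tau=\frac12\mu^2\,dt$, so $f^2$ is integrable. Define
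$$\varepsilon(\tau)^2=C_0L^2\int_\tau^\infty e^{\tau-s}f(s)^2\,ds.$$
Then $(\varepsilon^2)'\le\varepsilon^2$, $\varepsilon\to0$ and $\int^\infty\varepsilon^2\,d\tau<\infty$.

Since $\mu$ is nondecreasing, $f(s)\ge e^{\tau-s}f(\tau)$ for $s\ge\tau$. Hence $\varepsilon^2\ge\frac13C_0L^2f^2$. With $C_0$ large, Theorem 7 therefore applies for all large $\tau$, uniformly in $x_1$.

Gronwall's inequality shows that $\mathcal G$ is bounded. Then (12) shows that $\int q^3(r^4|A|^2+p^2)$ is integrable in $\tau$.

Now take $x_1=x_0$, and let $\mathcal M^j$ be the rescalings about $(x_0,T)$ at any scales $R_j\to0$. Since $L$ is arbitrary and $f\to0$, the following hold on every compact subset of $\mathbb R^3\times(-\infty,0)$:
$$\sup|V|\to0,\qquad\sup_j\,\sup_t\int_{M^j_t}(1+|A|^2)<\infty,\tag{17}$$
$$\iint\bigl(r^4|A|^2+p^2\bigr)\,dt\to0.\tag{18}$$

## 4. Embedded surfaces

### 4.1 Limits of slowly moving solutions

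Let $J$ be $(-\infty,0)$ or $(-\infty,0]$. Call a sequence of solutions $\mathcal M^j$ *slow* if their domains exhaust $\mathbb R^3\times J$, their parameters $\sigma_j$ tend to $0$, and (17) holds on compact subsets of $\mathbb R^3\times J$.

**Lemma 8.** *Every slow sequence has a subsequence with the following properties.*

(i) *The measures with density $-K$ on $M^j_t$ converge weakly to a nonnegative Radon measure $\omega$ on $\mathbb R^3$, independent of $t$. For compact $E\subset\mathbb R^3$ and $J'\subset J$,*
$$\limsup_j\ \sup_{t\in J'}\ \beta\int_{M^j_t\cap E}|A|^2\le\omega(E).$$

(ii) *Away from the locally finite set $S=\{z:\omega(\{z\})\ge\beta\varepsilon_0\}$, the flows converge locally in $C^2$ to a stationary, properly embedded $C^2$ surface $\Sigma\subset\mathbb R^3\setminus S$. The multiplicity of the convergence is finite and constant on each component of $\Sigma$.*

(iii) *The surface $\Sigma$ satisfies an equation $F_\infty(A,\nu)=0$, for which (2), (4) and (5) hold with $\sigma=0$. In particular $K\le0$ on $\Sigma$.*

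*Proof.* By (17) the measures converge along a subsequence at one fixed time. By (9) and (17), $\frac d{dt}\int\eta K\to0$ locally uniformly in $t$, for each $\eta\in C_c^2$. So they converge to the same limit at all times, locally uniformly in $t$. By (6), $-K\ge\beta|A|^2-o(1)$ on compact sets. This proves (i).

Near any point outside $S$, Lemma 6 bounds $|A|$ for large $j$. By Lemma 5 and the area bound, $\mathcal M^j$ then consists locally of boundedly many graphs with uniform Hölder bounds on $D^2u$ and $u_t$. A diagonal subsequence of these graphs converges in $C^2$. The limits are stationary because $V\to0$.

The functions $F_j$ are uniformly Lipschitz and bounded on bounded sets, so a subsequence converges to a function $F_\infty$ as in (iii). Each limit graph satisfies $F_\infty=0$.

The approximating sheets are disjoint, so two limit graphs which meet must touch on one side. They then coincide, by Section 2.2. This gives (ii), and $K\le0$ follows from (6). ∎

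Call $(x_0,t_0)$ a *planar point* of a solution if every sequence of scales $R_j\to0$ has a subsequence with the following property. The rescalings about $(x_0,t_0)$ converge in $C^2$, on compact subsets of $(\mathbb R^3\setminus\{0\})\times(-\infty,0)$, to a stationary plane through the origin with finite multiplicity $m\ge0$. For this definition the solution need only be defined for $x\ne x_0$ and $t<t_0$. Stationary $C^2$ solutions are allowed.

*In the situation of Theorem 3, every point $(x_0,T)$ is planar.* Indeed, by (17) the rescalings form a slow sequence. By (18) the measure $\omega$ vanishes away from the origin, so $S\subset\{0\}$. By (18) again, $A=0$ and $p=0$ on $\Sigma$. Each component of $\Sigma$ is therefore, away from the origin, a whole plane through the origin. Two such planes would intersect, so there is at most one.

### 4.2 Multiplicity one

**Proposition 9.** *At a planar point, every limit has multiplicity $m\le1$.*

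*Proof.* The idea is that the gap between two sheets cannot close as fast as the distance from the point. Put
$$\gamma=1-\frac{\lambda'}{2\Lambda'},\qquad\ell=\sqrt{\lambda'/8},\qquad Z=\{\ell/3\le|y|\le3\ell\}.$$
Let $m(R)$ be the number of components of $R^{-1}(M_{t_0-R^2}-x_0)\cap Z$. If $m(R)\ge2$, let $g(R)$ be the least distance between two of them.

I claim that there is $\theta\in(0,\frac14]$ such that, for all sufficiently small $R$,
$$m(\theta R)=m(R)<\infty,\qquad\text{and}\qquad g(\theta R)\ge2g(R)\ \text{ if }m(R)\ge2.\tag{19}$$
Since $0<g\le6\ell$, iterating (19) shows that $m(R)\le1$ for all small $R$. So the claim implies the proposition.

The constant $\theta$ will be fixed below in terms of $\lambda$ and $\Lambda$. It suffices to verify (19) along a subsequence of any given sequence $R_j\to0$.

By planarity, along a subsequence the rescaled flow consists of $m$ graphs over any fixed annulus in the limit plane, for $-1\le t\le-\theta^2$. These graphs tend to zero in $C^2$. They are single-valued because the sheets are disjoint and hence ordered by height. This proves $m(\theta R_j)=m(R_j)=m$ for large $j$.

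Suppose $m\ge2$. Let $w>0$ be the difference of any two of the graphs, and write $g=g(R_j)$. Then $w$ satisfies (7), with $|b|+|c|\to0$ as $j\to\infty$. At $t=-1$ we have $w\ge g$ for $\ell/2\le|x|\le2\ell$.

First consider the circle $|x|=\ell$. For $x_1$ on this circle, put $\zeta=1-4|x-x_1|^2/\ell^2$ on the disc $|x-x_1|\le\ell/2$. When $|b|+|c|\le1$,
$$\mathcal P\bigl(e^{-k(t+1)}\zeta^2\bigr)\le e^{-k(t+1)}\Bigl(-(k-1)\zeta^2+C\zeta-32\lambda'\ell^{-2}(1-\zeta)\Bigr).$$
This is nonpositive for a large constant $k=k(\lambda,\Lambda)$. The maximum principle on the disc gives
$$w\ge e^{-k}g\qquad\text{for }|x|=\ell,\ -1\le t\le-\theta^2.\tag{20}$$

Now let $v=(|x|/\ell)^\gamma+t$. For $0<|x|\le\ell$,
$$a^{ij}D_iD_jv\ge\gamma\ell^{-\gamma}|x|^{\gamma-2}\bigl(\lambda'-(1-\gamma)\Lambda'\bigr)\ge\frac{\lambda'}{4\ell^2}=2.$$
The set
$$\{v\ge0,\ |x|\le\ell,\ -1\le t\le-\theta^2\}$$
is compact and avoids $x=0$. So $\mathcal Pv<0$ on it for large $j$. On its parabolic boundary, either $v=0$, or $|x|=\ell$ and $v\le1$. By (20) and the maximum principle, $w\ge e^{-k}g\,v$ throughout this set.

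Because $\gamma<1$, we can fix $\theta\le\frac14$ so that
$$(\theta/4)^\gamma-\theta^2\ge4e^k\theta.$$
Then at $t=-\theta^2$ we have $w\ge4\theta g$ for $\theta\ell/4\le|x|\le4\theta\ell$. The graphs have small gradient, so their parts in $\theta Z$ are at distance at least $2\theta g$ from each other. This is the inequality in (19). ∎

### 4.3 Exclusion of handles

A single sheet could still carry small handles at the origin. These must now be ruled out.

**Proposition 10.** *In the situation of Theorem 3, for every $x_0\in U$ and $L\ge1$,*
$$\lim_{t\to T}\int_{M_t\cap B_{L\sqrt{T-t}}(x_0)}|A|^2=0.$$

*Proof.* Take rescalings $\mathcal M^j$ about $(x_0,T)$ which converge as in Lemma 8. It is enough to show that $\omega(\{0\})=0$.

Put $\Sigma^j=M^j_{-1}$. For large $j$, (6) gives $K<\frac14$ on $\Sigma^j\cap B_2$. So $\Sigma^j$ has no closed component in $B_2$. If the multiplicity is $0$, it follows that $\Sigma^j\cap B_2$ is empty, and we are done. By Proposition 9 we may therefore assume that the multiplicity is $1$.

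Call a ball $B\subset B_2$ *collared* if, after a similarity taking $B$ to $B_1$, the surface $\Sigma^j$ agrees in $\{\frac12<|y|<1\}$ with the graph of a function $u:\mathbb R^2\to\mathbb R$ satisfying
$$|u|\le\tfrac1{100},\qquad\operatorname{Lip}u\le\tfrac1{100}.$$
Since there are no closed components, $\Sigma^j\cap B$ is then a connected closed surface with one disc removed. Call its genus the *genus* of $B$.

The ball $B_1$ is collared for large $j$. If its genus is zero, the Gauss–Bonnet theorem gives
$$-\int_{\Sigma^j\cap B_1}K=\int_{\Sigma^j\cap\partial B_1}k_g-2\pi.\tag{21}$$
The right side tends to zero, as required.

Suppose instead that collared balls of positive genus exist for infinitely many $j$. For each such $j$ their radii have a positive infimum, since $\Sigma^j$ is smooth. Choose one whose radius is less than twice this infimum.

Translate, rotate and rescale $\mathcal M^j$ so that this ball becomes $B_1$ and time $-1$ becomes time $0$. The new sequence is slow, with $J=(-\infty,0]$. Its speed and total curvature are controlled by (17), and its area by (10) and (17).

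From now on, let $\Sigma^j$ denote the new slices at time $0$. Let $\Sigma$, $S$ and $\omega$ be given by Lemma 8 for the new sequence. In $\{\frac12<|y|<1\}$, the surface $\Sigma$ is a Lipschitz graph with at most finitely many points removed, and the convergence has multiplicity one.

*Step 1: each $z\in S\cap B_1$ is a planar point of the stationary solution $\Sigma$.*

For $y\in\Sigma$ near $z$, apply Lemma 6(ii) to $\mathcal M^j$ with centre $y$ and $\rho=|y-z|/4$. By Lemma 8(i), the relevant integrals are eventually bounded by
$$\beta^{-1}\omega\bigl(\{y':0<|y'-z|\le2|y-z|\}\bigr)+o(1).$$
The first term tends to zero as $y\to z$. Hence $|A|(y)=o(|y-z|^{-1})$ on $\Sigma$.

Inequality (10), centred at $z$, passes to the limit. It shows that $\Sigma$ has bounded area ratios at $z$, and that $((y-z)\cdot\nu)^2|y-z|^{-4}$ is integrable on $\Sigma$ near $z$.

So the rescalings of $\Sigma$ about $z$ have locally bounded area, and on compact subsets of $\mathbb R^3\setminus\{0\}$ they satisfy $\sup|A|\to0$ and $\int p^2\to0$. A subsequence therefore converges in $C^2$ to a finite union of planes through the origin. Since $\Sigma$ is embedded these planes cannot cross, so they coincide. Thus $z$ is planar.

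By Proposition 9, these limits have multiplicity at most one.

*Step 2: $\Sigma\cap B_1$ is connected.*

Otherwise $\Sigma$ has a component $\Sigma'\subset\bar B_{1/2}$. Its closure is $\Sigma'\cup S'$, where $S'\subset S$ is finite.

Every closed ball containing $S'$ contains $\Sigma'$. If one did not, the point of $\Sigma'\cup S'$ farthest from its centre would lie in $\Sigma'$ and would have $K>0$. Hence $S'$ is nonempty, and $\Sigma'$ lies in the polytope $\operatorname{conv}S'$.

Let $z\in S'$ be a vertex of this polytope, and choose $y_k\in\Sigma'$ with $y_k\to z$. By Step 1, a subsequence of $|y_k-z|^{-1}(\Sigma'-z)$ converges to a whole plane. This plane lies in the tangent cone of the polytope at a vertex, which is impossible.

So $\Sigma\cap B_1$ is connected. Consequently the convergence $\Sigma^j\to\Sigma$ has multiplicity one throughout $B_1\setminus S$.

*Step 3: $S\cap B_1$ is empty.*

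Let $z\in S\cap B_1$. Then $z\in\overline\Sigma$. Otherwise $\Sigma^j$ would eventually miss a small sphere about $z$. Having no closed components there, it would miss the enclosed ball, and $\omega(\{z\})$ would vanish.

By Step 1 there are therefore radii $\rho_k\to0$ for which $\rho_k^{-1}(\Sigma-z)$ converges to a plane with multiplicity one. By Step 2, if $k$ is large, the ball $B_{\rho_k}(z)$ is collared for $\Sigma^j$ for all large $j$.

Its radius is less than $\frac12$, so its genus is zero by the choice of the nearly minimal ball. Apply (21) to this ball, and let first $j\to\infty$ and then $k\to\infty$. The right side tends to zero. Hence $\omega(\{z\})=0$, contrary to $z\in S$.

*Step 4: sliding.*

Write $y=(x,y_3)$, and put $\Gamma=\Sigma\cap B_1\cap\{|x|\le\frac34\}$. By Steps 2 and 3, $\Gamma$ is a compact connected $C^2$ surface with boundary. It is diffeomorphic to the corresponding part of $\Sigma^j$ for large $j$, so it has positive genus. Over $\{\frac12<|x|\le\frac34\}$ it is a graph.

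Let $h\ge0$ be the largest number for which $\Gamma$ meets $\Gamma+he_3$. Suppose $h>0$. Then all common points lie over $\{|x|\le\frac12\}$, so they are interior points of both surfaces.

Slightly higher translates of $\Gamma$ are disjoint from $\Gamma$. So at each common point the two surfaces are tangent, and one lies locally on one side of the other. Both satisfy $F_\infty=0$, so they coincide nearby, by Section 2.2.

The intersection is thus nonempty, open and closed in $\Gamma$, and it misses $\partial\Gamma$. This contradicts connectedness.

Therefore $h=0$, and $\Gamma$ projects injectively to the plane. But a surface of positive genus does not embed in the plane. This contradiction completes the proof. ∎

### 4.4 The curvature bound

The proof of Theorem 3 can now be completed. Fix $x_0\in U$, and take $L=2$ in Section 3.4. Write $\mathcal E(x_1,\tau)$ and $\mathcal G(x_1,\tau)$ for the quantities of Theorem 7 centred at $x_1$.

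By Section 3.4, $\mathcal G(x_0,\tau)$ is bounded by some constant $G_0$ for large $\tau$. By Proposition 10 and (17), $\mathcal E(x_0,\tau)\to0$.

Given $\eta\in(0,1)$, choose $\tau_1$ so large that
$$\mathcal E(x_0,\tau_1)<\eta,\qquad\int_{\tau_1}^\infty\varepsilon^2\,d\tau<\eta.$$
By continuity, all $x_1$ in a neighbourhood of $x_0$ satisfy $\mathcal E(x_1,\tau_1)<\eta$ and $\mathcal G(x_1,\tau_1)<G_0+1$. For these $x_1$ and all $\tau\ge\tau_1$, the inequalities (12) give
$$\mathcal G(x_1,\tau)\le e^C(G_0+1),\qquad\mathcal E(x_1,\tau)\le\eta+Ce^C(G_0+1)\eta.$$

Since $q\ge\frac{15}{16}$ on $B_{1/2}$, we can choose $\eta$ so small that (11) implies
$$\int_{M_t\cap B_{\sqrt{T-t}}(x_1)}|A|^2\le\varepsilon_0$$
for all $x_1$ near $x_0$ and all $t$ near $T$. Apply Lemma 6(i) to a rescaling about $(x_0,T)$ at a small fixed scale. It shows that $|A|$ is bounded near $(x_0,T)$. A covering argument gives the bound on $U'\times[0,T)$.

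It remains to identify the limit. With $|A|$ bounded, the argument of Lemma 5 continues graphs of a definite size both forwards and backwards in time. Start from a time close to $T$, at which only finitely many sheets come near $x_0$. It follows that near $(x_0,T)$ the flow is a finite union of graphs, which extend to $t=T$ with Hölder bounds on $D^2u$ and $u_t$.

Each sheet through $(x_0,T)$ contributes a plane to the limit of the rescalings about that point. By Proposition 9 there is at most one such sheet. The other sheets avoid a smaller neighbourhood of $(x_0,T)$. This proves Theorem 3. ∎

### 4.5 Closed surfaces

To prove Theorem 4, put $\mu(t)=\sup_{s\le t}\max_{M_s}|V|$, and suppose that $\int_0^T\mu^2\,dt<\infty$. Then $\mu$ is integrable, so the surfaces stay in a compact set.

Apply Theorem 3 in finitely many coordinate balls, in each of which the coordinate speed is comparable to the Riemannian speed. It shows that $M_t$ converges to a closed embedded surface $M_T$, with uniform $C^{2,\alpha}$ bounds.

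Since $F$ is smooth, the Schauder estimates make the convergence smooth. Short-time existence from $M_T$ then continues the embedded solution beyond $T$, contrary to maximality. ∎
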